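\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{definition}
\newtheorem{observation}[lemma]{Observation}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\OPT}{\mathrm{OPT}}

\title{A Linear-Time Approximation Scheme for Positive Linear Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a \emph{positive linear program}, also called a mixed packing and covering program, we are given nonnegative matrices $P$ and $C$ and seek $x\geq 0$ with $Cx\geq\one$ and $Px\leq\lambda\one$, for $\lambda$ as small as possible. Near-linear time approximation schemes for these programs are well known, but on sparse inputs each of them loses at least a logarithmic factor. Grigorescu and Taziki recently removed this factor for one special case, the densest subgraph problem. We remove it for all positive linear programs. Our algorithm is deterministic and computes primal and dual $(1+\eps)$-approximate solutions in time
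\[
O\left(\frac{N}{\eps^2}\right),
\]
where $N$ is the number of nonzero coefficients. It can also be run in parallel with the same work and with depth polynomial in $\log N$ and $1/\eps$. In place of multiplicative weights, it uses an inverse barrier in which each constraint is weighted by its length. This one potential keeps the constraints satisfied and also bounds the rate at which the algorithm does work.

As consequences, we obtain linear-time approximation schemes for the weighted densest subhypergraph and directed densest subgraph problems, a linear-time $(1/2-\eps)$-approximation for the densest at-least-$k$ subgraph problem, and a linear-time $(2+\eps)$-approximation for makespan on unrelated machines.
\end{abstract}

\section{Introduction}

Given nonnegative matrices $P$ and $C$ with $N$ nonzero entries in total, the \emph{positive linear program} defined by them is
\begin{equation}\label{eq:lp}
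\lambda^*=\min\{\lambda \;:\; Px\leq\lambda\one,\ \ Cx\geq\one,\ \ x\geq0\}.
\end{equation}
The rows of $P$ are \emph{packing} constraints and the rows of $C$ are \emph{covering} constraints. Other positive right-hand sides are handled by scaling the rows. When $P$ has one row, \eqref{eq:lp} is a \emph{pure} covering program and its dual is a pure packing program. Examples of positive programs include fractional set cover, fractional hypergraph matching, load balancing, nonnegative linear systems, and zero-sum games with nonnegative payoffs.

Fast approximation schemes for these programs go back to Luby and Nisan \cite{LN93} and to Plotkin, Shmoys, and Tardos \cite{PST95}. For the feasibility version of \eqref{eq:lp} with $m$ constraints, Young \cite{Young01,Young14} obtained a $(1+\eps)$-approximation in time $O(N\log(m)/\eps^2)$, as well as a parallel algorithm whose work is larger by another logarithmic factor. Further near-linear algorithms for the mixed problem appear in \cite{MRWZ16,CQ18,Quanrud20}.

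More is known for pure programs. The randomized algorithm of Koufogiannakis and Young \cite{KY14} takes time $O(N+(m+n)\log(N)/\eps^2)$ with $n$ variables, which is linear on sufficiently dense inputs. Allen-Zhu and Orecchia \cite{AO19} and Wang, Rao, and Mahoney \cite{WRM16} gave randomized algorithms with running time $\tilde O(N/\eps)$. Very recently, Diakonikolas and Kornowski \cite{DK26} reached $\tilde O(N/\eps)$ work deterministically and in parallel. For fixed $\eps$ and sparse inputs, all of these bounds are $\Omega(N\log N)$.

The \emph{Densest Subgraph Problem (DSG)} asks for a vertex set $S$ of a graph that maximizes $|E[S]|/|S|$. Its optimum is the value of a positive program \cite{Charikar00,BGM14}, and its approximation schemes long had the same logarithmic overhead \cite{BGM14,CQT22}. Grigorescu and Taziki \cite{GT26} gave the first linear-time scheme, which takes time $O((n+m)\eps^{-3}\log\frac1\eps)$ on a graph with $n$ vertices and $m$ edges. Their method relies on blocking flows and cores of unweighted graphs. For the variant that requires $|S|\geq k$, they obtain a $(\frac12-\eps)$-approximation in time $O((n+m)\eps^{-1}\log^2 n\log\frac1\eps)$.

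\subsection{Our Results}

Young \cite{Young14} motivates his near-linear solver by calling linear running time ``something of a holy grail''. In view of \cite{GT26}, one would like to know whether linear time depends on the special structure of DSG.

\begin{quote}
\textit{Can every positive linear program be approximated to any fixed accuracy in time linear in its size?}
\end{quote}

Our main theorem shows that it can. Call a pair $(y,z)$ of nonnegative vectors a \emph{$\lambda$-certificate} if $C^\top z\leq P^\top y$ and $\one^\top z>\lambda\one^\top y$. By weak duality, such a pair proves that $\lambda<\lambda^*$.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given a positive linear program with $N$ nonzero entries and $0<\lambda^*<\infty$, and given $\eps\in(0,1)$, runs in time $O(N/\eps^2)$ and returns a number $\lambda$, a $\lambda$-certificate, and a vector $x\geq0$ with
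\[
Cx\geq\one\qquad\text{and}\qquad Px\leq(1+\eps)\lambda\one .
\]
\end{theorem}

The running time does not depend on the ratios between coefficients or on the lengths of the rows and columns. It improves Young's bound by a factor of $\log m$ for every $\eps$. To our knowledge, no linear-time approximation scheme was known even for unweighted fractional set cover, and even with randomization. For pure programs, the $\tilde O(N/\eps)$ algorithms above remain faster once $1/\eps$ exceeds a polylogarithm of $N$.

The same algorithm can be run in parallel with no loss in work. We have not tried to optimize the depth, which is larger than that of \cite{Young14,MRWZ16}.

\begin{theorem}\label{thm:parallel}
The output of Theorem~\ref{thm:main} can be computed deterministically with work $O(N/\eps^2)$ and depth $O(\eps^{-8}\log^6(N/\eps))$.
\end{theorem}

Next we return to dense subgraphs. In a hypergraph with edge weights $a$ and vertex weights $b$, the density of a vertex set $S$ is $a(E[S])/b(S)$. In a directed graph, the density of a pair $(S,T)$ is $|E(S,T)|/\sqrt{|S||T|}$ \cite{KV99}.

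\begin{theorem}\label{thm:dense}
There are deterministic algorithms that compute
\begin{enumerate}
\item[(i)] a $(1-\eps)$-approximate densest subhypergraph in time $O(N/\eps^2)$, if $|V|+\sum_{e\in E}|e|\leq N$ and the weights are positive integers bounded by $(N/\eps)^{O(1)}$;
\item[(ii)] a $(\frac12-\eps)$-approximate densest at-least-$k$ subgraph in time $O(n+m/\eps^2)$;
\item[(iii)] a $(1-\eps)$-approximate directed densest subgraph in time $O(n+m/\eps^{5/2})$.
\end{enumerate}
\end{theorem}

Part (i) extends the main theorem of \cite{GT26} and improves its dependence on $\eps$. Part (ii) makes their second theorem linear. The previous ratio in linear time was $\frac13$ \cite{AC09}, and $\frac12$ is optimal in polynomial time under the Small-Set Expansion Hypothesis \cite{Manurangsi18}. For part (iii), the earlier approximation schemes have polylogarithmic overhead on sparse graphs \cite{BGM14,SW20,MP26}.

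Finally, we consider the scheduling problem of Lenstra, Shmoys, and Tardos \cite{LST90}. Job $j$ takes time $p_{ij}$ on machine $i$, and the jobs must be assigned so as to minimize the largest load. They gave a $2$-approximation, and Li \cite{Li23} gave a $(2+\eps)$-approximation in near-linear time.

\begin{theorem}\label{thm:makespan}
There is a deterministic $(2+\eps)$-approximation algorithm for makespan on unrelated machines that runs in time $O(N/\eps^2)$, where $N$ is the number of pairs with $p_{ij}<\infty$.
\end{theorem}

\subsection{Preliminaries}

\paragraph{Notation.} Inequalities between vectors are coordinatewise. We write $\log$ for the binary logarithm and $\ln$ for the natural one. A \emph{power of two} may have a negative exponent. We index packing rows by $i$, covering rows by $k$, rows of either kind by $r$, and columns by $j$.

We assume that $C$ has at least one row, that no row of $P$ or $C$ is zero, and that no column of $P$ is zero. This loses no generality. A zero packing row can be dropped, and a variable that occurs in no packing row can be made large and removed together with the covering rows that contain it.

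\paragraph{Model of Computation.} We use the word RAM with words of $\Theta(\log(N/\eps))$ bits. The leading bit of a word can be found in constant time \cite{FW93}. An input coefficient is a binary floating-point number whose mantissa and exponent occupy $O(1)$ words. For Theorem~\ref{thm:parallel} we use the CREW PRAM with the same words. There the matrices are given both by rows and by columns, with pointers between the two copies of each entry.

\paragraph{The Grid.} For a power of two $\delta\leq1$, the \emph{$\delta$-grid} consists of the numbers $2^a(1+i\delta)$ with integers $a$ and $0\leq i<1/\delta$. Consecutive grid points differ by a factor of at most $1+\delta$. Given a quotient of two $O(1)$-word numbers, we can round it up to the grid and find the index of the resulting point in constant time.

\paragraph{Weak Duality.} We use weak duality in the following form.

\begin{observation}\label{obs:duality}
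Let $x,y,z\geq0$ satisfy $Cx\geq\one$, $Px\leq\lambda'\one$, and $\one^\top z>\lambda\one^\top y$. If $(C^\top z)_j\leq(P^\top y)_j$ whenever $x_j>0$, then $\lambda<\lambda'$.
\end{observation}
\begin{proof}
We have $\lambda\one^\top y<\one^\top z\leq z^\top Cx\leq y^\top Px\leq\lambda'\one^\top y$.
\end{proof}

\section{Techniques and New Ideas}

Suppose for this overview that $\lambda^*=1$. As in Young's algorithms \cite{Young01,Young14}, we grow $x$ from zero, give each row a price, increase variables that are profitable at the current prices, and drop covering rows once they are satisfied. With multiplicative weights, the prices are exponential in the row values. An error of $\eps$ in one row must be noticeable in a sum over $m$ rows, so the exponent has slope about $\log(m)/\eps$. Every row has this slope, including the rows that are far from being violated. This is where the factor $\log m$ comes from.

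\paragraph{A barrier weighted by row length.} We introduce a clock $t$ that runs from $0$ to about $1$, and give the rows the slacks
\[
s_i=\eps+(1+O(\eps))t-(Px)_i,\qquad s_k=\eps-t+(Cx)_k .
\]
If $d_r$ is the length of row $r$, our potential is essentially
\[
\Phi=\sum_r\frac{d_r}{s_r}.
\]
It starts at $O(N/\eps)$. Duality shows that we can always advance either a variable or the clock without increasing it. For this it is enough to know the prices $d_r/s_r^2$ up to a factor of $1+O(\eps)$.

Moving inverse barriers come from the spectral sparsifiers of Batson, Spielman, and Srivastava \cite{BSS12}. Related potentials are known to save logarithmic factors in iteration counts and regret bounds \cite{GK96,AB09,ALO15}. What is new here is the use of the weights $d_r$ to account for the running time.

\paragraph{The potential bounds the work.} Row $r$ must announce a new price, at cost $d_r$, whenever $\ln s_r$ moves by $\eps$. The clock moves $\ln s_r$ at speed about $1/s_r$. The cost per unit of clock time is therefore about
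\[
\frac1\eps\sum_r\frac{d_r}{s_r}=\frac{\Phi}{\eps}=O\left(\frac N{\eps^2}\right).
\]
The variables move each slack in the direction opposite to the clock, so their contribution is the same up to a boundary term. A row close to its barrier is updated very often, but the bound on $\Phi$ says that such rows make up a small part of the input. In this way we follow the principle of \cite{GT26} that high accuracy should be paid for only on small subinstances.

\paragraph{Lazy reports.} When a variable grows, we cannot afford to tell all of its rows. Instead, row $r$ asks each of its variables to report when its contribution has grown by about $\eps s_r/d_r$. After $O(d_r)$ reports, the row has moved enough to pay for them. This is the basic protocol of distributed threshold monitoring \cite{CMY11}. Grouping the thresholds by powers of two, as in \cite{KY14,Young14}, lets us do without a priority queue.

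\paragraph{Optimization and parallelism.} A binary search for $\lambda^*$ would cost more than a constant factor. We instead keep an estimate $\mu$ and raise it whenever the prices prove it too small. Each increment of $x$ is charged to the packing rows at the rate $1/\mu$ in force at that time, so raising $\mu$ changes no slack. To keep the number of parallel rounds small, we give the barrier an exponential tail below a slack of about $\eps/\log N$, and we increase all profitable variables together by multiplicative steps, as in \cite{LN93,Young01}.

\section{An $O(N/\eps^2)$ Time $(1+\eps)$ Approximation Algorithm for Positive Linear Programs}

We first solve instances with polynomially bounded integer entries. For the scheduling application, each column $j$ also has a \emph{release value} $\tau_j$, and is meant to be used only when the objective is at least $\tau_j$. In all other applications $\tau=0$.

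\begin{lemma}[Main Lemma]\label{lem:main}
Let $\delta\leq2^{-9}$ be a power of two. Suppose that $P$ and $C$ have at most $N$ nonzero entries, and that all entries of $P$, $C$, and $\tau$ are integers in $[0,U]$, where $U\leq(N/\delta)^{O(1)}$. In time $O(N/\delta^2)$ we can deterministically find $\lambda>0$ and $x,y,z\geq0$ such that
\begin{itemize}
\item $Cx\geq\one$ and $Px\leq(1+60\delta)\lambda\one$, and $x_j=0$ whenever $\tau_j>(1+\delta)\lambda$;
\item $\one^\top z>\lambda\one^\top y$, and $(C^\top z)_j\leq(P^\top y)_j$ whenever $\tau_j\leq\lambda$.
\end{itemize}
\end{lemma}

In this section and the next, the grid is the $\delta$-grid and $B=\log(N/\delta)$.

\subsection{The Barrier Framework}

Let $d_r$ be one more than the number of nonzero entries in row $r$, and let $D=\sum_rd_r$, so that $4\leq D\leq2N$. Let $s_0$ be the largest power of two that is at most $\delta/\lceil\log D\rceil$, and set
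\[
\gamma=\frac{\delta s_0}{16},\qquad\theta=1+11\delta,\qquad\beta=\theta^4 .
\]
Since $\delta\leq2^{-9}$, we have $\theta\geq e^{10\delta}$ and $\beta\leq1+48\delta$.

The algorithm maintains nondecreasing \emph{counters}, all initially zero: a clock $t$, and two counters $x_j,w_j$ for each column $j$. The \emph{slacks} of a packing row $i$ and of a covering row $k$ are
\[
s_i=\delta+\beta t-(Pw)_i,\qquad s_k=\delta-t+(Cx)_k .
\]
Row $r$ \emph{contains} a counter $v$ if $v$ has a nonzero coefficient in $s_r$, and $a_{r,v}$ denotes the absolute value of that coefficient. Thus row $r$ contains exactly $d_r$ counters. A covering row is eventually \emph{retired}. All rows that are not retired are \emph{active}.

\begin{definition}
Let $\ell(s)=\max\{s,s_0\}$, and let
\[
f(s)=\begin{cases}1/s&\text{if }s\geq s_0,\\ e^{1-s/s_0}/s_0&\text{if }s<s_0,\end{cases}
\qquad\qquad g(s)=-f'(s)=\frac{f(s)}{\ell(s)} .
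\]
The \textbf{potential} is $\Phi=\sum_{r\text{ active}}d_rf(s_r)$. The \textbf{true price} of an active row $r$ is $d_rg(s_r)$, and that of a retired row is zero. We write $\bar y$ and $\bar z$ for the vectors of true prices of the packing and covering rows.
\end{definition}

The functions $f$ and $g$ are positive, continuous, and decreasing. Initially $\Phi=D/\delta$.

\begin{observation}\label{obs:f}
The following hold for all real $s$ and $\sigma$.
\begin{enumerate}
\item[(a)] $|(\ln f)'(s)|=1/\ell(s)\leq f(s)$.
\item[(b)] If $|s-\sigma|\leq\delta\ell(\sigma)$, then $|\ell(s)-\ell(\sigma)|\leq\delta\ell(\sigma)$ and $|\ln g(s)-\ln g(\sigma)|\leq3\delta$.
\item[(c)] If $f(s)\leq D/\delta$, then $s\geq-\delta$.
\end{enumerate}
\end{observation}
\begin{proof}
Part (a) follows from the definitions. For (b), the function $\ell$ is $1$-Lipschitz, and $|(\ln g)'|\leq2/\ell$ away from $s_0$. Hence $\ln g$ changes by at most $2\delta/(1-\delta)\leq3\delta$. For (c), if $s<s_0$, then $e^{1-s/s_0}\leq Ds_0/\delta\leq D$, so $s\geq-s_0\ln D\geq-\delta$.
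\end{proof}

\subsection{Description of the Algorithm}

\paragraph{Refreshing a Row.} The algorithm makes its decisions using \emph{stored prices}, which form vectors $y$ and $z$. To \emph{refresh} row $r$, we first evaluate it exactly. If it is a covering row and $(Cx)_r\geq1$, we retire it and set its stored price to zero. Otherwise we do the following.
\begin{itemize}
\item Record $\sigma_r=s_r$ and $\ell_r=\ell(\sigma_r)$.
\item Set the stored price to a grid point within a factor $e^{2\delta}$ of $d_rg(\sigma_r)$.
\item For each counter $v$ in the row, set the \emph{mesh} $h_{r,v}$ to the power of two that satisfies
\begin{equation}\label{eq:mesh}
\frac{\delta\ell_r}{16d_r}<a_{r,v}h_{r,v}\leq\frac{\delta\ell_r}{8d_r}.
\end{equation}
\end{itemize}
We write $h(v)$ for the smallest mesh $h_{r,v}$ among the active rows $r$ that contain $v$.

\paragraph{Epochs and Reports.} Each refresh that does not retire a row starts a new \emph{epoch} of that row. The epoch is \emph{complete} once the row is refreshed again. The \emph{travel} of row $r$ in its current epoch is $\sum_va_{r,v}(v-v^0)$, where $v^0$ is the value of $v$ at the start of the epoch.

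The counters move in \emph{rounds}. Suppose that a round moves $v$ from $\alpha$ to $\alpha'$. Then $v$ \emph{reports} its new value to every active row $r$ containing it for which $(\alpha,\alpha']$ includes a multiple of $h_{r,v}$. The \emph{reported travel} of $r$ is defined like the travel, with each $v$ replaced by the last value it reported to $r$ in this epoch, or by $v^0$ if it has not reported.

Every round ends with the procedure \textsc{Settle}. It sends the reports and then refreshes each active row $r$ whose reported travel is at least $\delta\ell_r/4$. If all covering rows are then retired, it stops the algorithm.

\paragraph{The Main Loop.} The algorithm keeps a nondecreasing grid point $\mu$ as its estimate of the optimum. Column $j$ is \emph{eligible} if
\[
\tau_j\leq\mu\qquad\text{and}\qquad\theta\,(P^\top y)_j\leq\mu\,(C^\top z)_j .
\]
We always have $(P^\top y)_j>0$. An eligible column therefore meets an active covering row, so both $h(x_j)$ and $h(w_j)$ are defined for it. Algorithm~\ref{alg:main} has two kinds of rounds, \emph{column rounds} and \emph{ticks}.

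\begin{algorithm}[ht]
\caption{Solving a positive linear program in linear time.}\label{alg:main}
\begin{algorithmic}[1]
\State Set all counters to $0$ and refresh every row
\State $\mu\gets$ the largest power of two that is at most $1/(2NU)$
\Loop\Comment{one iteration is a \emph{phase}}
  \State $J\gets$ the set of eligible columns
  \While{$J\neq\emptyset$}\Comment{a \emph{column round}}
    \ForAll{$j\in J$ simultaneously}
      \State $\Delta_j\gets$ the least power of two with $\mu\Delta_j\geq\max\{\gamma x_j,\ \min\{h(x_j),\mu h(w_j)\}\}$
      \State $w_j\gets w_j+\Delta_j$, \quad $x_j\gets x_j+\mu\Delta_j$
    \EndFor
    \State \textsc{Settle}
    \State Remove from $J$ the columns that are no longer eligible
  \EndWhile
  \If{$\one^\top z\leq\theta^3\,\one^\top y$}
    \State $t\gets t+\gamma$; \quad \textsc{Settle}\Comment{a \emph{tick}}
  \Else
    \State $\mu\gets$ the next grid point\Comment{a \emph{raise}}
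  \EndIf
\EndLoop
\end{algorithmic}
\end{algorithm}

Since $\mu$ never decreases, $x\leq\mu w$ holds throughout.

\subsection{Structural Invariants}

For the analysis, we view a round as moving the counters continuously along a line segment.

\begin{lemma}\label{lem:invariants}
At every moment of the algorithm the following hold.
\begin{enumerate}
\item[(a)] Every active row $r$ has travel at most $\delta\ell_r$, and its stored and true prices are within a factor $\sqrt\theta$ of each other.
\item[(b)] $\Phi\leq D/\delta$.
\item[(c)] $t\leq1+4\delta$ and $Pw\leq(1+55\delta)\one$, and $(Cx)_k\leq1+2\delta$ for every active covering row $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
The statements hold initially, and refreshes and raises preserve them. We assume that they hold at the start of a round and prove them throughout the round.

(a) At the start of the round, the reported travel of $r$ is less than $\delta\ell_r/4$. The unreported growth of each counter $v$ is less than $h_{r,v}$. By \eqref{eq:mesh}, the travel is less than $3\delta\ell_r/8$.

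A tick adds at most $\beta\gamma\leq\delta\ell_r/2$ to the travel. In a column round, the choice of $\Delta_j$ and the inequality $x_j\leq\mu w_j$ give
\[
\mu\Delta_j\leq2\gamma x_j+2h(x_j)\qquad\text{and}\qquad\Delta_j\leq2\gamma w_j+2h(w_j).
\]
By (c), the value $(Pw)_r$ or $(Cx)_r$ of the row is at most $2$ at the start of the round. Hence the round adds at most
\[
4\gamma+2\sum_va_{r,v}h_{r,v}\leq\frac{\delta s_0}4+\frac{\delta\ell_r}4\leq\frac{\delta\ell_r}2 .
\]
The travel thus stays below $\delta\ell_r$, and so $|s_r-\sigma_r|\leq\delta\ell_r$. By Observation~\ref{obs:f}(b), the two prices are within a factor $e^{5\delta}\leq\sqrt\theta$.

(b) During a column round, the derivative of $\Phi$ along the segment is
\[
\sum_{j\in J}\Delta_j\left((P^\top\bar y)_j-\mu(C^\top\bar z)_j\right)\leq\frac1{\sqrt\theta}\sum_{j\in J}\Delta_j\left(\theta(P^\top y)_j-\mu(C^\top z)_j\right)\leq0,
\]
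because all columns in $J$ are eligible. During a tick,
\[
\frac{d\Phi}{dt}=\one^\top\bar z-\beta\,\one^\top\bar y\leq\sqrt\theta\left(\one^\top z-\theta^3\,\one^\top y\right)\leq0 .
\]

(c) An active covering row $k$ had $(Cx)_k<1$ at its last refresh, so $\ell_k\leq2$. By (a), it now has $(Cx)_k\leq1+2\delta$. By (b) and Observation~\ref{obs:f}(c), every active row has slack at least $-\delta$. Some covering row $k$ is active during the round, and therefore $t\leq2\delta+(Cx)_k\leq1+4\delta$. Finally,
\[
(Pw)_i\leq2\delta+\beta t\leq2\delta+(1+48\delta)(1+4\delta)\leq1+55\delta.\qedhere
\]
\end{proof}

In particular, the slack of an active row always lies in $[-\delta,2]$. Next we show that every raise is justified by a dual solution.

\begin{claim}\label{clm:certificate}
Just before a raise, the vectors $y'=\theta^3y$ and $z'=\mu z$ satisfy $\one^\top z'>\mu\one^\top y'$, and $(C^\top z')_j\leq(P^\top y')_j$ whenever $\tau_j\leq\mu$. Moreover, $\mu\leq2NU$ at all times.
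\end{claim}
\begin{proof}
The first inequality is the condition for a raise. Let $\tau_j\leq\mu$. Since $J$ is now empty, column $j$ was ineligible at some moment of the current phase. At that moment $\mu(C^\top z)_j<\theta(P^\top y)_j$, and Lemma~\ref{lem:invariants}(a) gives
\[
\mu(C^\top\bar z)_j\leq\theta^2(P^\top\bar y)_j .
\]
There has been no tick since then, so $\bar y$ has not decreased and $\bar z$ has not increased. The displayed inequality therefore still holds. Returning to stored prices gives $\mu(C^\top z)_j\leq\theta^3(P^\top y)_j$.

Suppose that a raise occurred with $\mu\geq NU$. Then $\tau_j\leq\mu$ for all $j$. Since $C\one\geq\one$ and $P\one\leq NU\one$, Observation~\ref{obs:duality} gives $\mu<NU$, a contradiction. Hence $\mu\leq(1+\delta)NU$ at all times.
\end{proof}

It follows that there are $O(B/\delta)$ raises. By Lemma~\ref{lem:invariants}(c), there are at most $2/\gamma=O(\log(N)/\delta^2)$ ticks. Both numbers are $O(N/\delta^2)$.

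\subsection{Charging the Work to the Potential}

The next lemma is the reason that no logarithmic factor appears.

\begin{lemma}\label{lem:epochs}
After any number of rounds, let $e_r$ be the number of complete epochs of row $r$. Then
\[
\sum_rd_re_r\leq\frac{25D}{\delta^2}.
\]
\end{lemma}
\begin{proof}
Let $V_r$ be the total variation of $\ln f(s_r)$ over the time in which $r$ has been active. Write $V_r=V_r^{\mathrm{tick}}+V_r^{\mathrm{col}}$ according to the kind of round. During a tick, $s_r$ moves at most $\beta$ times as fast as $t$. Integrating over the ticks gives
\begin{align*}
\sum_rd_rV_r^{\mathrm{tick}}&\leq\beta\int\sum_{r\text{ active}}\frac{d_r}{\ell(s_r)}\,dt\leq\beta\int\Phi\,dt&&\rhd\text{ Observation~\ref{obs:f}(a)}\\
&\leq\frac{2D}\delta.&&\rhd\text{ Lemma~\ref{lem:invariants}(b), (c)}
\end{align*}

Let $s_r^{\mathrm{end}}$ be the current slack of $r$, or its slack at retirement if it is retired. Initially $f(s_r)=1/\delta$. For a packing row, ticks decrease $f(s_i)$ and column rounds increase it, so
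\[
V_i^{\mathrm{col}}-V_i^{\mathrm{tick}}=\ln\bigl(\delta f(s_i^{\mathrm{end}})\bigr)\leq\delta f(s_i^{\mathrm{end}}).
\]
For a covering row the directions are reversed. Since $s_k^{\mathrm{end}}\leq2$,
\[
V_k^{\mathrm{col}}-V_k^{\mathrm{tick}}=-\ln\bigl(\delta f(s_k^{\mathrm{end}})\bigr)\leq\ln\frac2\delta .
\]
Combining the three bounds with $\delta\Phi\leq D$ gives
\[
\sum_rd_rV_r\leq\frac{4D}\delta+D+D\ln\frac2\delta\leq\frac{5D}\delta .
\]

Within a round, all moving counters push $s_r$ in the same direction. The travel of an epoch is therefore exactly the total variation of $s_r$ in that epoch. In a complete epoch it is at least $\delta\ell_r/4$, while $\ell(s_r)\leq(1+\delta)\ell_r$ throughout. By Observation~\ref{obs:f}(a), the epoch contributes at least $\delta/(4(1+\delta))\geq\delta/5$ to $V_r$. Thus $e_r\leq5V_r/\delta$, and the lemma follows.
\end{proof}

\begin{claim}\label{clm:reports}
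The algorithm sends $O(N/\delta^2)$ reports and makes $O(N/\delta^2)$ increments of individual columns. In particular, it terminates.
\end{claim}
\begin{proof}
Fix an epoch of row $r$ and a moment at which its reported travel is less than $\delta\ell_r/4$. Suppose that counter $v$ has sent $q_v$ reports to $r$ in this epoch. Its reported growth is then at least $(q_v-1)h_{r,v}$. By \eqref{eq:mesh}, we get $\sum_v(q_v-1)<4d_r$, so there have been fewer than $5d_r$ reports. The round that completes the epoch adds at most $d_r$ more. The total number of reports is thus at most $6\sum_rd_r(e_r+1)$, which is $O(N/\delta^2)$ by Lemma~\ref{lem:epochs}.

An increment of column $j$ increases $x_j$ by at least $h(x_j)$ or increases $w_j$ by at least $h(w_j)$. In either case it causes a report. Ticks and raises were bounded above.
\end{proof}

\begin{claim}\label{clm:runtime}
Algorithm~\ref{alg:main} can be implemented in time $O(N/\delta^2)$.
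\end{claim}
\begin{proof}
We show that, after $O(N+B/\delta)$ time for initialization, a refresh of row $r$ costs $O(d_r)$, and each report, column increment, tick, and raise costs $O(1)$. The claim then follows from Lemma~\ref{lem:epochs} and Claim~\ref{clm:reports}.

\emph{Arithmetic.} The meshes, the steps $\Delta_j$, the nonzero stored prices, and $\mu$ are grid points between $2^{-O(B)}$ and $2^{O(B)}$. Also $w_j\leq2$ and $x_j\leq4NU$. Hence all counters, slacks, and sums below are fixed-point numbers with $O(B)$ bits, and we maintain them exactly.

If $\sigma_r\geq s_0$, the stored price is $d_r/\sigma_r^2$ rounded up to the grid. Otherwise $g(\sigma_r)=e^u/s_0^2$ for some $0<u\leq1+\delta/s_0=O(B)$. We precompute the $O(B/\delta)$ values $e^{i\delta/2}$ in this range, each within a factor $e^{\delta/2}$, by repeated multiplication with $O(B)$ bits of precision. A table lookup gives $d_rg(\sigma_r)$ within a factor $e^\delta$, and we round the result up to the grid.

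\emph{Reports.} For each counter $v$, we group the active rows containing $v$ by their mesh $h_{r,v}$. The nonempty groups are kept in a doubly linked list in increasing order of mesh, so the first group gives $h(v)$. An interval that contains a multiple of a power of two contains a multiple of each smaller power of two. The groups that must receive a report thus form a prefix of the list, and we stop scanning at the first group outside it. A row updates its reported travel in constant time per report.

The initial lists are built by one counting sort on the exponents of all meshes. At a later refresh, $\ell_r$ changes by a factor in $[1-\delta,1+\delta]$, so each mesh is halved, doubled, or unchanged. The new group of the row is therefore the old group, or a neighbor of it, or a new group that is inserted next to it. This takes constant time per counter, as does the removal of a retired row.

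\emph{Eligible columns.} We maintain $\one^\top y$, $\one^\top z$, $P^\top y$, and $C^\top z$ at cost $O(d_r)$ per refresh. The \emph{key} of column $j$ is $\max\{\tau_j,\theta(P^\top y)_j/(C^\top z)_j\}$ rounded up to the grid, or $\infty$ if the denominator is zero. A column is eligible exactly when its key is at most $\mu$. We keep a list of the eligible columns. For each of the $O(B/\delta)$ grid points in $(\mu,2NU]$, we keep a list of the columns with that key. A change of key moves one column between lists, and a raise appends one list to the eligible list. The cost of forming and filtering $J$ is charged to the column increments.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
When the algorithm stops, all covering rows are retired, so $Cx\geq\one$. Also $Px\leq\mu Pw\leq(1+55\delta)\mu\one$. Each column of $P$ has an entry that is at least $1$, so $x_j<2\mu$ for all $j$. Then $Cx\geq\one$ forces $\mu>1/(2NU)$, and hence at least one raise has occurred.

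Let $\lambda$ be the value of $\mu$ just before the last raise. The final value of $\mu$ is at most $(1+\delta)\lambda$, and only columns with $\tau_j\leq\mu$ were ever increased. This gives the first item. The second item holds for the vectors of Claim~\ref{clm:certificate} at the last raise. To avoid copying the prices at every raise, we run the algorithm a second time and stop it at that point.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

It remains to bound the coefficients. We use a truncation in the style of \cite{LN93}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\delta$ be the largest power of two that is at most $\eps/512$. Rescale each variable by a power of two so that $\max_iP_{ij}\in[1,2)$ for all $j$. Then multiply $C$ by a power of two so that $\min_k\max_jC_{kj}\in[1,2)$, and let $k_0$ attain this minimum. These scalings can be undone exactly in the output. The vector $\one$ now shows that $\lambda^*\leq2N$.

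Let $R$ be the least power of two that is at least $8N^2/\delta$. Delete every covering row that has an entry larger than $R$. Row $k_0$ survives. Round the remaining entries of $C$ up to multiples of $1/R$ to get $C'$. Round the entries of $P$ down to multiples of $1/R$, and drop any zero rows, to get $P'$. We apply Lemma~\ref{lem:main} to $(RP',RC')$ with $\tau=0$ and $U=R^2$, and multiply the primal vector by $R$. This gives a $\lambda$-certificate for $(P',C')$ and a vector $x'$ with $C'x'\geq\one$ and $P'x'\leq(1+60\delta)\lambda\one$.

Because of the directions of rounding, the certificate padded with zeros is a $\lambda$-certificate for $(P,C)$. Hence $\lambda\leq2N$. Every column of $P'$ has an entry that is at least $1$, so $x'_j\leq2\lambda\leq4N$. Row $k_0$ of $C'$ has entries at most $2$, so $1\leq4N\lambda$. The rounding errors are therefore small:
\[
(Px')_i\leq(1+60\delta)\lambda+\frac{2N\lambda}R\leq(1+61\delta)\lambda,\qquad(Cx')_k\geq1-\frac{4N^2}R\geq1-\delta
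\]
for every packing row $i$ and every surviving covering row $k$.

We return $x=(1+2\delta)x'+\one/R$. The first term satisfies the surviving covering rows and the second term satisfies the deleted ones. The second term adds at most $2N/R\leq\delta/(4N)\leq\delta\lambda$ to each packing row. Thus $Px\leq(1+65\delta)\lambda\one\leq(1+\eps)\lambda\one$.
\end{proof}

\section{A Parallel Implementation with Linear Work}

We first bound the number of rounds.

\begin{claim}\label{clm:rounds}
Algorithm~\ref{alg:main} performs $O(B^3/\delta^4)$ rounds and raises.
\end{claim}
\begin{proof}
Every phase except possibly the last ends with a tick or a raise, so there are $O(B/\delta^2)$ phases. After its first increment, $x_j$ lies between $2^{-O(B)}$ and $4NU$, and each further increment multiplies it by at least $1+\gamma$. A column is therefore incremented $O(B/\gamma)=O(B^2/\delta^2)$ times. The set $J$ only shrinks during a phase, so some column takes part in all column rounds of that phase. Hence each phase has $O(B^2/\delta^2)$ rounds.
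\end{proof}

We must also deliver the messages of a round without paying for a general sort. Since there are few rounds, an additive overhead in each round is affordable.

\begin{proof}[Proof of Theorem~\ref{thm:parallel}]
The reduction in the proof of Theorem~\ref{thm:main} takes linear work and logarithmic depth, so it suffices to implement Algorithm~\ref{alg:main}. Let $T=\Theta(B^3/\delta^4)$ be an upper bound from Claim~\ref{clm:rounds}. If $T^2\geq N/\delta^2$, the sequential algorithm already has depth $O(T^2)$. Assume from now on that $T^2<N/\delta^2$.

We use the data structures of Claim~\ref{clm:runtime}, storing each group of rows and each list of columns as an array. A round consists of the following batches.
\begin{enumerate}
\item Move the counters. Each moved counter scans a prefix of its $O(B)$ groups, and the reports are listed using prefix sums.
\item Collect the reports by row, update the reported travels, and refresh the rows that are due.
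\item Collect the price changes by column, and update the sums and the keys.
\item Collect the mesh changes by their old and new groups, and the key changes by their old and new lists. Perform the deletions and insertions.
\end{enumerate}
A raise is a single batch of insertions.

The reports of a round belong to distinct pairs $(r,v)$, and the same is true of the price changes and of the mesh changes. Each pair has a fixed position among the $D$ pairs in row order, and another in counter order. Lemma~\ref{lem:sort}(b) in Appendix~\ref{app:parallel}, with $L=T$, therefore collects $q$ items by row or by counter with work $O(q+N/T+T)$ and depth $O(T)$. Meshes and listed keys take only $O(B/\delta)$ values, so a further stable sort by Lemma~\ref{lem:sort}(a) collects the items by group or by list. The arrays are then updated as described in Appendix~\ref{app:parallel}.

New groups are linked in before the rows move, and empty groups are unlinked afterwards. We do this one mesh value at a time. This takes $O(B)$ steps, and in each step the affected groups belong to different counters. The initial lists are built in the same way.

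Each round thus has depth $O(T)$. Its amortized work is a constant times its sequential cost, plus $O(N/T+T)$. The total depth is $O(T^2)=O(B^6/\delta^8)$, and the total work is $O(N/\delta^2+N+T^2)=O(N/\delta^2)$.
\end{proof}

\section{Linear-Time Approximations for Dense Subgraph Problems}

In this section we prove Theorem~\ref{thm:dense}. We assume that there is at least one edge, and we set aside isolated vertices. As before, $\delta$ is the largest power of two that is at most $\eps/512$.

\subsection{Weighted Hypergraphs and the At-Least-$k$ Problem}

We solve the usual load-balancing program and round its dual by level sets, following Charikar \cite{Charikar00}.

\begin{proof}[Proof of Theorem~\ref{thm:dense}(i)]
Take a variable $x_{e,v}$ for each edge $e$ and each $v\in e$. Apply Lemma~\ref{lem:main} to the constraints
\[
\sum_{e\ni v}a_ex_{e,v}\leq\lambda\quad(v\in V),\qquad\qquad\sum_{v\in e}b_vx_{e,v}\geq1\quad(e\in E).
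\]
For every vertex set $S$, the primal solution gives
\[
a(E[S])\leq\sum_{e\in E[S]}\sum_{v\in e}a_eb_vx_{e,v}\leq(1+60\delta)\lambda\,b(S).
\]
The dual solution satisfies $b_vz_e\leq a_ey_v$ for $v\in e$. With $\pi_v=y_v/b_v$, this gives
\[
\sum_ea_e\min_{v\in e}\pi_v\geq\one^\top z>\lambda\sum_vb_v\pi_v .
\]
Raise every $\pi_v$ to at least $\delta\max_u\pi_u/b(V)$, and then round it up to the $\delta$-grid. The left side does not decrease, and the right side grows by a factor of at most $(1+\delta)^2$. The level sets $S_\alpha=\{v:\pi_v\geq\alpha\}$ of the new vector therefore satisfy
\[
\int_0^\infty a(E[S_\alpha])\,d\alpha>\frac{\lambda}{(1+\delta)^2}\int_0^\infty b(S_\alpha)\,d\alpha .
\]
So some nonempty level set has density at least $\lambda/(1+\delta)^2$, which is at least $1-\eps$ times the optimum. The values $\pi_v$ lie among $O(\log(N/\delta)/\delta)$ consecutive grid points. We bucket each vertex by $\pi_v$ and each edge by $\min_{v\in e}\pi_v$, and find the best level set by suffix sums.
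\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}(ii)]
Give all vertices and edges weight $1$. Create a new vertex $o$ of weight $k$ and add it to every edge. In the resulting hypergraph, every set of positive density has the form $S\cup\{o\}$, and its density is $|E[S]|/(|S|+k)$. If $|S|\geq k$, this is at least half of $|E[S]|/|S|$. Part (i) thus finds a set $S$ for which $|E[S]|/(|S|+k)$ is at least $(1-\eps)/2$ times the at-least-$k$ optimum. If $|S|<k$, we pad it to size $k$ with arbitrary vertices of the input graph. The result has density at least $|E[S]|/\max\{|S|,k\}\geq|E[S]|/(|S|+k)$.
\end{proof}

\subsection{Directed Graphs}

Let $\rho(S,T)=|E(S,T)|/\sqrt{|S||T|}$, and let $(S^*,T^*)$ attain the maximum value $\rho^*$. A known reduction \cite{Charikar00,SW20} guesses $r^*=\sqrt{|S^*|/|T^*|}$ and solves a weighted undirected instance for each guess. There are $\Omega(\log n)$ guesses. As in \cite{MP26}, we prune vertices of low degree from each instance. We show that the pruned instances have linear size in total.

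\begin{proof}[Proof of Theorem~\ref{thm:dense}(iii)]
For $r>0$, let
\[
\rho_r(S,T)=\frac{2r|E(S,T)|}{|S|+r^2|T|}.
\]
By the AM--GM inequality, $\rho_r(S,T)\leq\rho(S,T)$, and $\rho_{r^*}(S^*,T^*)=\rho^*$. Thus the expression $2r^*|E(S,T)|-\rho^*(|S|+(r^*)^2|T|)$ is never positive, and it is zero at $(S^*,T^*)$. Removing one vertex from $S^*$ or from $T^*$ shows that
\begin{equation}\label{eq:degrees}
\frac{\rho^*}{2\deg^+(u)}\leq r^*\leq\frac{2\deg^-(v)}{\rho^*}\qquad\text{for all }u\in S^*,\ v\in T^* .
\end{equation}

Let $S_i$ be the set of vertices with out-degree in $[2^i,2^{i+1})$, and let $T_j$ be the set of vertices with in-degree in $[2^j,2^{j+1})$. Let $\rho_0$ be the largest power of two that is at most the maximum of $\rho(S_i,T_j)$ over nonempty classes. We can compute $\rho_0$ in linear time, and $\rho_0\leq\rho^*$.

Let $\eta$ be the largest power of two that is at most $\sqrt\eps$. For each point $r$ of the $\eta$-grid, define a bipartite graph $G_r$. It joins a left copy of $u$ to a right copy of $v$ for each arc $uv$ with
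\begin{equation}\label{eq:window}
\frac{\rho_0}{2\deg^+(u)}\leq r\leq\frac{4\deg^-(v)}{\rho_0},
\end{equation}
and it has no isolated vertices. Its edges have weight $2r$, its left vertices have weight $1$, and its right vertices have weight $r^2$.

We first bound the total size. Let $m_i$ be the number of arcs with tail in $S_i$, and let $m'_j$ be the number with head in $T_j$. Then $|S_i|\leq m_i/2^i$ and $|T_j|\leq m'_j/2^j$, so
\[
|E(S_i,T_j)|\leq2\rho_0\sqrt{|S_i||T_j|}\leq\rho_0\,2^{-(i+j)/2}(m_i+m'_j).
\]
Say that the arcs in $E(S_i,T_j)$ have \emph{level} $q=i+j-2\log\rho_0$. Summing over the pairs $(i,j)$ of level $q$ shows that at most $2^{1-q/2}m$ arcs have that level. For such an arc, the upper bound in \eqref{eq:window} is less than $2^{q+5}$ times the lower bound. The arc therefore appears in $O((1+\max\{q,0\})/\eta)$ of the graphs. Their total size is
\[
O\Bigl(\frac m\eta\Bigl(1+\sum_{q\geq1}q\,2^{-q/2}\Bigr)\Bigr)=O\left(\frac m{\sqrt\eps}\right),
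\]
and they can be built within this time by bucketing the copies of the arcs by $r$.

Now let $r=\alpha r^*$ be $r^*$ rounded up to the $\eta$-grid, so that $1\leq\alpha\leq1+\eta$. By \eqref{eq:degrees}, the graph $G_r$ contains all of $E(S^*,T^*)$. Its maximum density is thus at least
\[
\rho_r(S^*,T^*)=\frac{2\alpha}{1+\alpha^2}\,\rho^*\geq\left(1-\frac{\eta^2}2\right)\rho^*\geq\left(1-\frac\eps2\right)\rho^* .
\]
Scale all weights by a common power of two so that they become integers bounded by $(m/\eps)^{O(1)}$. Apply part (i) with accuracy $\eps/2$ to the disjoint union of the graphs. The returned set has density at least $(1-\eps)\rho^*$, and hence so does its part in some graph $G_{r'}$. This part is a pair $(S,T)$ with $\rho(S,T)\geq\rho_{r'}(S,T)\geq(1-\eps)\rho^*$.
\end{proof}

\section{A Linear-Time $(2+\eps)$-Approximation for Makespan on Unrelated Machines}

The release values of Lemma~\ref{lem:main} replace the usual search over the makespan. We round with the slots of Shmoys and Tardos \cite{ST93}, leaving slack as in \cite{Li23}, and find the matching by Euler partitions \cite{Gabow76}. To keep this step linear, each job is rounded at its own precision.

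\begin{proof}[Proof of Theorem~\ref{thm:makespan}]
Let $\delta$ be as before. We first assign each job that takes zero time on some machine, and let $n$ be the number of remaining jobs. With $L=\max_j\min_ip_{ij}$, we have $L\leq\OPT\leq nL$. Discard the pairs with $p_{ij}>nL$, and round the other times up to multiples of a power of two in $(\delta L/(2n),\delta L/n]$. This increases $\OPT$ by a factor of at most $1+\delta$. After scaling, the times are positive integers of size $O(n^2/\delta)$.

Apply Lemma~\ref{lem:main} to the constraints $\sum_jp_{ij}x_{ij}\leq\lambda$ and $\sum_ix_{ij}\geq1$, with release values $\tau_{ij}=p_{ij}$. If $\OPT\leq\lambda$ in the rounded instance, an optimal schedule would use only pairs with $\tau_{ij}\leq\lambda$, contradicting Observation~\ref{obs:duality}. Hence $\lambda<\OPT$. Multiply $x$ by $1+\delta$, and then decrease entries until $\sum_ix_{ij}=1+\delta$ for every job $j$.

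\paragraph{Slots.} On each machine $i$, order the jobs by nonincreasing $p_{ij}$. One radix sort does this for all machines in time $O(N/\delta)$. Pour the amounts $x_{ij}$ in this order into consecutive \emph{slots} of capacity $1$. Each amount is cut into at most three positive \emph{pieces}, and the pieces are the edges of a bipartite graph between jobs and slots.

Consider a matching in this graph that covers all jobs. The job in the first slot of a machine takes time at most $(1+\delta)\lambda$. The job in a later slot takes no longer than any job with a piece in the preceding slot, and that slot is full. The load of machine $i$ is therefore at most
\[
(1+\delta)\lambda+\sum_jp_{ij}x_{ij}\leq(1+\delta)(2+60\delta)\lambda .
\]
Including the initial rounding, this is a $(2+\eps)$-approximation. It remains to find such a matching.

\paragraph{Finding the Matching.} Let $n_j$ be the number of machines available to job $j$, and let $q_j$ be the least power of two that is at least $3n_j/\delta$. Round the pieces of $j$ down to multiples of $1/q_j$. They lose at most $\delta$ in total, so we can decrease them further, in multiples of $1/q_j$, until they sum to exactly $1$.

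We now run a stage for each power of two $q$, from $\max_jq_j$ down to $2$. At the start of stage $q$, every piece is a multiple of $1/q$, each job has total $1$, and each slot has total at most $1$. Consider the subgraph of pieces that are odd multiples of $1/q$. In time linear in its size, partition it into closed trails and open trails, so that each vertex of odd degree ends exactly one open trail and no other vertex ends any. Along each trail, alternately add and subtract $1/q$.

Closed trails have even length, so vertices of even degree keep their totals. This includes all jobs, because $q$ is even. The total of a slot of odd degree is an odd multiple of $1/q$. It is thus at most $1-1/q$ before the stage and at most $1$ after it. All pieces are now nonnegative multiples of $2/q$, and we delete those that are zero. After the last stage, the remaining pieces form the desired matching.

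Job $j$ has no odd piece while $q>q_j$, so we ignore it in those stages. In a stage with $q\leq q_j$, it has at most $\min\{3n_j,q\}$ pieces. Summing over the stages, its total cost is $O(n_j\log\frac1\delta)$. The matching is therefore found in time $O(N\log\frac1\eps)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALO15} Zeyuan Allen-Zhu, Zhenyu Liao, and Lorenzo Orecchia. Spectral sparsification and regret minimization beyond matrix multiplicative updates. In \emph{STOC}, 2015.

\bibitem{AO19} Zeyuan Allen-Zhu and Lorenzo Orecchia. Nearly linear-time packing and covering LP solvers. \emph{Mathematical Programming}, 175:307--353, 2019.

\bibitem{AC09} Reid Andersen and Kumar Chellapilla. Finding dense subgraphs with size bounds. In \emph{WAW}, 2009.

\bibitem{AB09} Jean-Yves Audibert and S\'ebastien Bubeck. Minimax policies for adversarial and stochastic bandits. In \emph{COLT}, 2009.

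\bibitem{BGM14} Bahman Bahmani, Ashish Goel, and Kamesh Munagala. Efficient primal-dual graph algorithms for MapReduce. In \emph{WAW}, 2014.

\bibitem{BSS12} Joshua Batson, Daniel A. Spielman, and Nikhil Srivastava. Twice-Ramanujan sparsifiers. \emph{SIAM Journal on Computing}, 41(6), 2012.

\bibitem{Charikar00} Moses Charikar. Greedy approximation algorithms for finding dense components in a graph. In \emph{APPROX}, 2000.

\bibitem{CQ18} Chandra Chekuri and Kent Quanrud. Randomized MWU for positive LPs. In \emph{SODA}, 2018.

\bibitem{CQT22} Chandra Chekuri, Kent Quanrud, and Manuel R. Torres. Densest subgraph: Supermodularity, iterative peeling, and flow. In \emph{SODA}, 2022.

\bibitem{CMY11} Graham Cormode, S. Muthukrishnan, and Ke Yi. Algorithms for distributed functional monitoring. \emph{ACM Transactions on Algorithms}, 7(2), 2011.

\bibitem{DK26} Jelena Diakonikolas and Guy Kornowski. Nearly-tight oracle complexity of packing and covering linear programs. arXiv:2611.30805, 2026.

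\bibitem{FW93} Michael L. Fredman and Dan E. Willard. Surpassing the information theoretic bound with fusion trees. \emph{Journal of Computer and System Sciences}, 47(3), 1993.

\bibitem{Gabow76} Harold N. Gabow. Using Euler partitions to edge color bipartite multigraphs. \emph{International Journal of Computer and Information Sciences}, 5(4), 1976.

\bibitem{GT26} Elena Grigorescu and Mehrshad Taziki. A linear-time approximation scheme for the densest subgraph problem. arXiv:2608.11094, 2026.

\bibitem{GK96} Michael D. Grigoriadis and Leonid G. Khachiyan. Coordination complexity of parallel price-directive decomposition. \emph{Mathematics of Operations Research}, 21(2), 1996.

\bibitem{KV99} Ravindran Kannan and V. Vinay. Analyzing the structure of large graphs. Technical report, 1999.

\bibitem{KY14} Christos Koufogiannakis and Neal E. Young. A nearly linear-time PTAS for explicit fractional packing and covering linear programs. \emph{Algorithmica}, 70(4), 2014.

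\bibitem{LST90} Jan Karel Lenstra, David B. Shmoys, and \'Eva Tardos. Approximation algorithms for scheduling unrelated parallel machines. \emph{Mathematical Programming}, 46, 1990.

\bibitem{Li23} Shi Li. Nearly-linear time LP solvers and rounding algorithms for scheduling problems. In \emph{ICALP}, 2023. arXiv:2111.04897.

\bibitem{LN93} Michael Luby and Noam Nisan. A parallel approximation algorithm for positive linear programming. In \emph{STOC}, 1993.

\bibitem{MRWZ16} Michael W. Mahoney, Satish Rao, Di Wang, and Peng Zhang. Approximating the solution to mixed packing and covering LPs in parallel $\tilde O(\epsilon^{-3})$ time. In \emph{ICALP}, 2016.

\bibitem{Manurangsi18} Pasin Manurangsi. Inapproximability of maximum biclique problems, minimum $k$-cut and densest at-least-$k$-subgraph from the small set expansion hypothesis. \emph{Algorithms}, 11(1):10, 2018.

\bibitem{MP26} Slobodan Mitrovi\'c and Theodore Pan. Sparsification framework for directed densest subgraph. arXiv:2610.00846, 2026.

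\bibitem{PST95} Serge A. Plotkin, David B. Shmoys, and \'Eva Tardos. Fast approximation algorithms for fractional packing and covering problems. \emph{Mathematics of Operations Research}, 20(2), 1995.

\bibitem{Quanrud20} Kent Quanrud. Nearly linear time approximations for mixed packing and covering problems without data structures or randomization. In \emph{SOSA}, 2020.

\bibitem{SW20} Saurabh Sawlani and Junxing Wang. Near-optimal fully dynamic densest subgraph. In \emph{STOC}, 2020.

\bibitem{ST93} David B. Shmoys and \'Eva Tardos. An approximation algorithm for the generalized assignment problem. \emph{Mathematical Programming}, 62, 1993.

\bibitem{WRM16} Di Wang, Satish Rao, and Michael W. Mahoney. Unified acceleration method for packing and covering problems via diameter reduction. In \emph{ICALP}, 2016.

\bibitem{Young01} Neal E. Young. Sequential and parallel algorithms for mixed packing and covering. In \emph{FOCS}, 2001.

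\bibitem{Young14} Neal E. Young. Nearly linear-work algorithms for mixed packing/covering and facility-location linear programs. arXiv:1407.3015, 2014.

\end{thebibliography}

\appendix

\section{Parallel Sorting and Batched Sets}\label{app:parallel}

We record the elementary primitives used in the proof of Theorem~\ref{thm:parallel}. Prefix sums of $q$ numbers take work $O(q)$ and depth $O(\log q)$. We use them to filter arrays and to allocate processors and memory.

\begin{lemma}\label{lem:sort}
Let $L\geq1$ be an integer, and suppose that we are given $q$ items with integer keys.
\begin{enumerate}
\item[(a)] If the keys lie in $[0,L)$, the items can be stably sorted with work $O(q+L)$ and depth $O(L+\log q)$.
\item[(b)] If the keys are distinct and lie in $[0,M)$, the items can be sorted with work $O(q+M/L+L)$ and depth $O(L+\log M)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), cut the input into $\lceil q/L\rceil$ blocks of at most $L$ items, and count the keys in each block sequentially. Prefix sums over the $O(q+L)$ counts give the first output position for each pair of a key and a block. Each block then writes out its items sequentially.

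For (b), first use (a) to sort the items by their residue modulo $L$. Keep a count for each of the $\lceil M/L\rceil$ possible quotients, and process the residues in increasing order. Items with the same residue have distinct quotients, so in one step each of them can read and increment the count of its quotient. Every item thus learns its rank among the items with the same quotient. Prefix sums over the final counts give the output positions.
\end{proof}

We store a set as an array, and each member records its own position. To insert $q$ members, we append them, doubling the capacity as needed. To delete $q$ members, we remove the last $q$ cells and move the surviving members of those cells into the remaining holes. Either operation takes amortized work $O(q)$ and logarithmic depth, and different sets can be updated at the same time.

\end{document}
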